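\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{janson}{Janson's inequality}
\newtheorem*{disjlem}{Disjointness lemma}
\newtheorem*{chen}{Ruzsa--Chen theorem}

\theoremstyle{definition}
\newtheorem*{defx}{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{ntt}{Notation}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\bb}{\mathbf{b}}

\begin{document}

\title{Additive bases below the logarithmic threshold}
\author{Claude}
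\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r_{\A,h}(n)$ count the ordered representations of $n$ as a sum of $h$ elements of $\A\subseteq\N$. We construct a set with
\[ 1\leq r_{\A,2}(n)\ll \frac{\log n}{\log\log n}. \]
This improves Erd\H{o}s's bound $O(\log n)$ and disproves the conjecture that $\limsup r_{\A,2}(n)/\log n>0$ for every basis of order $2$. The counting function of the basis can be given any sufficiently regular order of growth $f$ with $x^{1/2}\ll f(x)\ll x$, at the cost of an additional term $f(n)^2/n$ in the upper bound.

For every $h\geq2$ and every such regular $f$ with $(x\log x)^{1/h}\ll f(x)\ll x$, we also determine exactly when $r_{\A,h}(n)\asymp f(n)^h/n$ can be achieved. This answers a question of T\'afula.
\end{abstract}
\maketitle

\section{Introduction}
Let $\N=\{0,1,2,\ldots\}$. For $\A\subseteq\N$, write $A(x):=|\A\cap[0,x]|$, and let $r_{\A,h}(n)$ be the number of $h$-tuples of elements of $\A$ with sum $n$. We call $\A$ an \emph{$h$-basis} if $r_{\A,h}(n)\geq1$ for all $n\in\N$; we do not ask that $h$ be minimal.

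Erd\H{o}s and Tur\'an \cite{erdtur} conjectured that $r_{\A,2}$ is unbounded for every $2$-basis. In answer to a question of Sidon, Erd\H{o}s \cite{erdos} proved that there is a $2$-basis with $r_{\A,2}(n)\asymp\log n$, and Erd\H{o}s and Tetali \cite{erdtet} did the same for every order $h$. Erd\H{o}s \cite[p.~132]{erdos} also asked whether every $2$-basis satisfies
\begin{equation}\label{conj}
 \limsup_{n\to\infty}\frac{r_{\A,2}(n)}{\log n}>0.
\end{equation}
This is a well-known strong form of the Erd\H{o}s--Tur\'an conjecture. T\'afula \cite[Conjecture 1.6]{taf26} conjectured that the upper limit is at least $1$; the analogous statement for weighted sums fails \cite{taflin}. Later constructions of $2$-bases have given good constants \cite{dubickas}, efficient algorithms \cite{kol}, and an explicit example with $r_{\A,2}(n)=n^{o(1)}$ \cite{jpsz}. Ruzsa \cite{ruzsa} found a $2$-basis for which $r_{\A,2}$ is bounded in mean square. To our knowledge, no pointwise bound $o(\log n)$ was known.

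Call a positive, locally integrable function $f$ on $[x_0,\infty)$, where $x_0\geq1$, \emph{admissible} if
\[ \int_{x_0}^x\frac{f(t)}{t}\,\mathrm{d}t\asymp f(x). \]
T\'afula \cite{taf19} extended the Erd\H{o}s--Tetali theorem to such functions. In its corrected form, his theorem gives an $h$-basis with
\begin{equation}\label{goal}
 A(x)\asymp f(x)\qquad\text{and}\qquad r_{\A,h+\ell}(n)\asymp\frac{f(n)^{h+\ell}}{n}\quad\text{for each }\ell\geq0,
\end{equation}
provided that $(x\log x)^{1/h}\ll f(x)\ll x^{1/(h-1)-\eps}$. For $h=2$ the upper restriction is only $f(x)\ll x$.

The factor $\log x$ is there because a set with independently chosen elements needs about $\log n$ expected representations in order to miss no large $n$. We avoid it for $h=2$ by using a random set that represents every integer by construction. The argument has three steps.
\begin{enumerate}[I.]
 \item At each scale, build a random block which represents all the integers of that scale with the right multiplicity. When the multiplicity is small, this will hold for every outcome.\label{stepI}
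 \item Show that a block meets any set that is well spread in residue classes as an independent random set would, and that the union of the earlier blocks is well spread.\label{stepII}
 \item Deduce a Poisson-type upper tail for the representations that use two different blocks.\label{stepIII}
\end{enumerate}
A Poisson variable of bounded mean exceeds a large multiple of $\log n/\log\log n$ with probability less than $n^{-3}$. This explains the shape of our result.

\begin{mainthm}
Let $f$ be admissible with $x^{1/2}\ll f(x)\ll x$, and put $F(x):=f(x)^2/x$. There is a $2$-basis $\A$ with $A(x)\asymp f(x)$ such that:
\begin{enumerate}[(a)]
 \item $\displaystyle F(n)\ll r_{\A,2}(n)\ll F(n)+\frac{\log n}{\log\big(2+\frac{\log n}{F(n)}\big)}$;\smallskip
 \item $\displaystyle\sum_{x_0\leq n\leq x}\exp\bigg(c\,\frac{r_{\A,2}(n)}{F(n)}\bigg)\ll x$ for some $c>0$;\smallskip
 \item $\displaystyle r_{\A,2+\ell}(n)\asymp\frac{f(n)^{2+\ell}}{n}$ for each $\ell\geq1$.
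\end{enumerate}
In particular, there is a $2$-basis with $A(x)\asymp x^{1/2}$ and
\[ r_{\A,2}(n)\ll\frac{\log n}{\log\log n}, \]
so \eqref{conj} is false.
\end{mainthm}

When $F(x)\gg\log x$, parts (a) and (c) give back the case $h=2$ of \eqref{goal}. When $F(x)=o(\log x)$, the upper bound in (a) is $o(\log n)$. For $f(x)=x^{1/2}$, part (b) shows that every moment of $r_{\A,2}$ is bounded, which strengthens Ruzsa's theorem.

Our second result concerns the upper end of the range, for all $h$. T\'afula \cite[Theorems 1.3 and 1.4]{taf26} obtained $r_{\A,h}(n)\asymp f(n)^h/n$ for admissible $f(x)\ll x$ in two further cases:
\begin{itemize}
 \item $f(x)^h/x$ is increasing and $\gg\log x$;
 \item $(x\psi(x))^{1/h}\ll f(x)\ll(x\psi(x))^{1/(h-1)}$ for some increasing, slowly varying $\psi(x)\gg\log x$.
\end{itemize}
He asked whether $(x\log x)^{1/h}\ll f(x)\ll x$ is always enough. Both cases satisfy condition (iii) below, which turns out to be the exact criterion.

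\begin{thm}\label{range}
Let $h\geq2$, and let $f$ be admissible with $(x\log x)^{1/h}\ll f(x)\ll x$. The following are equivalent:
\begin{enumerate}[(i)]
 \item some $h$-basis satisfies \eqref{goal};
 \item some $\A\subseteq\N$ satisfies $r_{\A,h}(n)\asymp f(n)^h/n$;
 \item $f(y)^{h-1}/y\ll f(x)^h/x$ uniformly for $x\geq y\geq y_0$, for some $y_0$.
\end{enumerate}
For each $h\geq3$ there is an admissible $f$ in this range for which they fail.
\end{thm}

The blocks in Step \ref{stepI} are made from Ruzsa's bases of cyclic groups. Ruzsa \cite{ruzsa} already joined such bases along a sequence of scales, and Jain, Pham, Sawhney and Zakharov \cite{jpsz} used them as the digit sets of a mixed radix expansion. We translate each digit set by a random amount depending on the preceding digits, a device familiar from random Cantor sets \cite{labpra,shmsuo}, and we use coprime radices at different scales. The Main Theorem is proved in Sections \ref{sec:space}--\ref{sec:conc} and Theorem \ref{range} in Section \ref{sec:range}. Section \ref{sec:rem} lists what remains open, including the Erd\H{o}s--Tur\'an conjecture itself.

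\begin{ntt}
The symbols $\ll$, $\asymp$, $O$ and $o$ have their usual meaning, for large values of the argument unless a range is given. Implied constants may depend on $f$, $h$ and $\ell$. In statements about random sets they do not depend on the outcome. For a finitely supported function $w$ and a set $X$ we write $w(X):=\sum_{x\in X}w(x)$. Residue classes are regarded as subsets of $\Z$.
\end{ntt}

\section{Preliminaries}

\subsection{Probabilistic tools}
Let $S$ be a finite sum of independent random variables with values in $[0,V]$, and let $\mu\geq\E S$. For $u\geq1$ and $0\leq y\leq V$, convexity gives $u^{y/V}\leq1+(u-1)y/V$. Hence
\begin{equation}\label{mgf}
 \log\E\,u^{S/V}\leq(u-1)\mu/V\qquad(u\geq1).
\end{equation}
With $u=e$, Markov's inequality yields
\begin{equation}\label{tail}
 \Pr(S\geq2\mu+yV)\leq e^{-y}\qquad(y\geq0).
\end{equation}

In the next two statements, $\omega\subseteq\N$ is a random set whose elements are chosen independently.

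\begin{janson}[{\cite[Theorem 2.14]{jlr}}]
Let $Y$ count the members of a finite family of finite sets that lie in $\omega$. Put $\overline{\Delta}:=\sum\Pr(E\cup E'\subseteq\omega)$, summed over the ordered pairs of members with $E\cap E'\neq\varnothing$, including those with $E=E'$. Then
\[ \Pr(Y\leq\tfrac12\E Y)\leq\exp\big(-(\E Y)^2/(8\overline{\Delta})\big). \]
\end{janson}

For a family of disjoint sets the bound is $\exp(-\E Y/8)$. The next lemma is a standard variant of the one in \cite{erdtet}; see also \cite{janruc}.

\begin{disjlem}
Consider a finite family of $t$-tuples, each with distinct entries. Let $Y$ count those lying in $\omega$, and let $\Delta$ be the largest number of these that contain a common integer. If $D>0$, $\mu\geq\E Y$ and $y>2\mu$, then
\[ \Pr(Y\geq y\text{ and }\Delta\leq D)\leq(2\mu/y)^{y/(2tD)}. \]
\end{disjlem}
\begin{proof}
Put $s:=\lceil y/(2tD)\rceil$. On the event in question, each tuple meets at most $tD$ of the tuples in $\omega$, and $(s-1)tD<y/2$. So $\omega$ contains at least $(y/2)^s$ sequences of $s$ pairwise disjoint tuples. By independence, the expected number of such sequences is at most $\mu^s$. Apply Markov's inequality.
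\end{proof}

\subsection{Bases of cyclic groups}
The following result goes back to Ruzsa \cite{ruzsa}. We quote it in the form proved by Chen \cite{chen}. The constant has since been lowered \cite{dsz}, but its value plays no role here.

\begin{chen}
For every $m\geq1$ there is $S\subseteq\Z/m\Z$ such that each element of $\Z/m\Z$ has at least $1$ and at most $288$ ordered representations as a sum of two elements of $S$.
\end{chen}

Such a set has $|S|^2\leq288m$, so $|S|\leq17\sqrt m$.

\subsection{Regular variation}
Let $f$ be admissible. The function
\[ g(x):=1+\int_{x_0}^{\max(x,x_0)}\frac{f(t)}{t}\,\mathrm{d}t\qquad(x\geq1) \]
is nondecreasing, $g\asymp f$, and $xg'(x)/g(x)\asymp1$ for almost all large $x$. Our theorems are unaffected when $f$ is replaced by a function of the same order. We may therefore assume from now on that $f:[1,\infty)\to[1,\infty)$ is nondecreasing and that, for some $\kappa\geq\theta>0$,
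\begin{equation}\label{reg}
 (y/x)^{\theta}\ll f(y)/f(x)\ll(y/x)^{\kappa}\qquad(y\geq x\geq1).
\end{equation}
In particular $f(x)\asymp f(y)$ when $x\asymp y$. Summing over dyadic intervals also gives
\begin{equation}\label{sum}
 \sum_{1\leq n\leq x}\frac{f(n)^t}{n}\asymp f(x)^t\qquad(t\geq1\text{ fixed}).
\end{equation}

\section{The random blocks (Step \ref{stepI})}\label{sec:space}
Until the end of Section \ref{sec:conc}, $f$ is as in the Main Theorem. After multiplying $f$ by a constant, we may assume that $1\leq F(x)\ll x$ for all $x\geq1$.

Let $q\geq2$ and $m\geq1$ be integers. Take sets $S_1\subseteq\Z/q^3\Z$, $S_2\subseteq\Z/q\Z$ and $S_3\subseteq\Z/m\Z$ from the Ruzsa--Chen theorem. Define the \emph{digits} of $x\in\Z$ by
\begin{gather*}
 x\equiv x_1+q^3x_2+q^4x_3\pmod{q^4m},\\
 0\leq x_1<q^3,\qquad 0\leq x_2<q,\qquad 0\leq x_3<m.
\end{gather*}
For each $x_1$ choose $\sigma(x_1)\in\Z/q\Z$, and for each pair $(x_1,x_2)$ choose $\tau(x_1,x_2)\in\Z/m\Z$, all uniformly and independently. Put
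\[ \T(q,m):=\{x\in\Z: x_1\in S_1,\ x_2\in S_2+\sigma(x_1),\ x_3\in S_3+\tau(x_1,x_2)\}. \]
This is a union of classes modulo $q^4m$.

\begin{lem}\label{cover}
For every outcome and every $n\in\Z$, the number of ordered pairs of classes $x,y$ modulo $q^4m$ in $\T(q,m)$ with $x+y\equiv n$ is between $1$ and $288^3$.
\end{lem}
\begin{proof}
There are between $1$ and $288$ choices of $x_1,y_1\in S_1$ with $x_1+y_1\equiv n\pmod{q^3}$. Fix one. The congruence modulo $q^4$ now prescribes $x_2+y_2$ modulo $q$. It therefore prescribes the sum of the two elements $x_2-\sigma(x_1)$ and $y_2-\sigma(y_1)$ of $S_2$, which leaves between $1$ and $288$ choices of $x_2,y_2$. Once these are fixed, the same argument applies to $x_3,y_3$.
\end{proof}

For each $i\geq1$ fix a prime $q_i$ with $2^i<q_i<2^{i+1}$, and put
\[ N_i:=q_i^7,\qquad I_i:=[N_i,3N_{i+1})\cap\Z,\qquad f_i:=f(N_i),\qquad F_i:=F(N_i). \]
Then $N_{i+1}<2^{14}N_i$ and $|I_i|<2^{16}N_i$. Also $f_i=F_i^{1/2}q_i^{7/2}$, and $\sum_{j\leq i}f_j\ll f_i$ by \eqref{reg}.

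\begin{defx}[The blocks]
Call $i$ \emph{sparse} if $F_i\leq\log N_i$, and \emph{dense} otherwise. Let $\B_1,\B_2,\ldots$ be independent random sets with the following laws.
\begin{itemize}
 \item If $i$ is sparse, $\B_i:=\T(q_i,m_i)\cap I_i$, where $m_i:=\lceil q_i^3/F_i\rceil$.
 \item If $i$ is dense, $\B_i$ contains each element of $I_i$ independently with probability $p_i:=\min\{1,8f_i/N_i\}$.
\end{itemize}
We write $\A_i:=\bigcup_{j<i}\B_j$.
\end{defx}

For sparse $i$, the period $Q_i:=q_i^4m_i$ satisfies $Q_i\leq N_i$ and $N_i/Q_i\asymp F_i$. Only sparse indices occur when $f(x)=x^{1/2}$.

\begin{lem}\label{block}
With probability $1-O(N_i^{-2})$ we have $|\B_i|\ll f_i$ and
\[ r_{\B_i,2}(n)\ll F_i\quad(n\in\N),\qquad r_{\B_i,2}(n)\gg F_i\quad(3N_i\leq n<3N_{i+1}). \]
\end{lem}
\begin{proof}
The first bound follows from the second, because $|\B_i|^2=\sum_{n<6N_{i+1}}r_{\B_i,2}(n)$. Note also that $n-x\in I_i$ whenever $3N_i\leq n<3N_{i+1}$ and $N_i\leq x<2N_i$.

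Let $i$ be sparse. Each class modulo $Q_i$ has $O(F_i)$ elements in $I_i$, and at least $\lfloor N_i/Q_i\rfloor\gg F_i$ elements in $[N_i,2N_i)$. By Lemma \ref{cover}, both bounds on $r_{\B_i,2}$ hold for every outcome.

Let $i$ be dense. The number of pairs $x<y$ in $\B_i$ with $x+y=n$ is binomial with mean $O(F_i)$. Since $F_i>\log N_i$, by \eqref{tail} it is $O(F_i)$ except with probability $N_i^{-3}$. If $3N_i\leq n<3N_{i+1}$, its mean is at least
\[ \tfrac12N_ip_i^2=\tfrac12\min\{N_i,64F_i\}\gg F_i. \]
By Janson's inequality it is below half its mean with probability $O(N_i^{-4})$. Sum these probabilities over $n<6N_{i+1}$.
\end{proof}

\section{The fundamental lemma (Step \ref{stepII})}
The next lemma is a substitute for \eqref{mgf} when the block is sparse.

\begin{lem}[Fundamental lemma]\label{fund}
Let $i$ be sparse, let $w:I_i\to[0,\infty)$, and let $V,W>0$. Suppose that
\begin{itemize}
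 \item $w(R)\leq W$ for every class $R$ modulo $q_i^3$;
 \item $w(R\cap\B_i)\leq V$ for every class $R$ modulo $q_i^4$ and every outcome of $\B_i$.
\end{itemize}
If $u\geq1$ and $17(u-1)W\leq V\sqrt{m_i}$, then
\[ \log\E\,u^{w(\B_i)/V}\leq2\cdot17^3\,(u-1)\,\frac{W}{V}\Big(\frac{F_i}{q_i}\Big)^{1/2}. \]
\end{lem}
\begin{proof}
Write $q=q_i$ and $m=m_i$, and put
\[ \delta_2:=|S_2|/q\leq17q^{-1/2},\qquad\delta_3:=|S_3|/m\leq17m^{-1/2}. \]
Let $\T'$ be the set of integers with $x_1\in S_1$ and $x_2\in S_2+\sigma(x_1)$. It is a union of classes modulo $q^4$.

First condition on $\sigma$. The variables $w(R\cap\B_i)$, for the classes $R\subseteq\T'$ modulo $q^4$, depend on distinct shifts $\tau(x_1,x_2)$ and so are independent. They lie in $[0,V]$ and have means $\delta_3w(R)$. By \eqref{mgf},
\[ \E\big(u^{w(\B_i)/V}\,\big|\,\sigma\big)\leq e^{\lambda w(\T')},\qquad\text{where }\lambda:=(u-1)\delta_3/V. \]

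Next consider the variables $w(R\cap\T')$, for the classes $R\in S_1$ modulo $q^3$. They depend on distinct shifts $\sigma(x_1)$, lie in $[0,W]$, and have means $\delta_2w(R)\leq\delta_2W$. The hypothesis gives $\lambda W\leq1$, so $e^{\lambda W}-1\leq2\lambda W$. A second application of \eqref{mgf} gives
\[ \log\E\,e^{\lambda w(\T')}\leq2\lambda\delta_2|S_1|W=2(u-1)\frac WV\,\delta_2\delta_3|S_1|. \]
Finally, $\delta_2\delta_3|S_1|\leq17^3q/\sqrt m\leq17^3(F_i/q)^{1/2}$.
\end{proof}

We first take $w$ to be the indicator of a residue class. This is where the coprimality of the $q_i$ is used.

\begin{lem}\label{spread}
There is a constant $K\geq1$ such that the following hold with probability $1-O(N_i^{-1})$:
\begin{enumerate}[(i)]
 \item $|\A_i|\leq Kf_i$;
 \item if $i$ is sparse, then $\A_i$ has at most $K(F_iq_i)^{1/2}$ elements in each class modulo $q_i^3$, and at most $K$ elements in each class modulo $q_i^4$.
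\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $i$ is large. The blocks with $N_j\leq N_i^{1/2}$ lie in an interval of length $O(N_i^{1/2})=O(f_i)$. Applying Lemma \ref{block} to the other blocks with $j<i$ proves (i).

Let $i$ be sparse. We treat the two cases
\[ (d,u)=(q_i^3,\,2)\qquad\text{and}\qquad(d,u)=(q_i^4,\,q_i^{1/7}) \]
together. Fix a class $R$ modulo $d$, and let $J$ be the set of $j<i$ with $3N_{j+1}>d$. The other blocks in $\A_i$ lie in $[0,d)$, so
\[ |\A_i\cap R|\leq1+X,\qquad\text{where }X:=\sum_{j\in J}|\B_j\cap R|. \]
For $j\in J$ we have $q_j\gg d^{1/7}$. With $L:=2^{16}+1$, we claim that
\begin{equation}\label{oneblock}
 \log\E\,u^{|\B_j\cap R|/L}\ll u\bigg(\frac{f_j}{d}+\Big(\frac{\log N_i}{q_j}\Big)^{1/2}\bigg)\qquad(j\in J).
\end{equation}

If $j$ is dense, then $|\B_j\cap R|$ is binomial with mean at most $p_j(1+|I_j|/d)\ll f_j/d$, and \eqref{mgf} gives the claim.

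If $j$ is sparse, let $w$ be the indicator of $R\cap I_j$. As $q_j$ is coprime to $d$, a class modulo $q_j^4$ has weight at most $1+2^{16}q_j^3/d\leq L$. A class modulo $q_j^3$ has weight at most $W:=1+2^{16}q_j^4/d$. In both cases $uW\ll q_j$, while $\sqrt{m_j}\geq q_j^{3/2}(\log N_j)^{-1/2}$. So Lemma \ref{fund} applies with $V=L$. It gives \eqref{oneblock}, since
\[ W(F_j/q_j)^{1/2}\ll(F_j/q_j)^{1/2}+f_j/d. \]

The blocks are independent, so summing \eqref{oneblock} gives
\begin{equation}\label{allblocks}
 \log\E\,u^{X/L}\ll u\big(f_i/d+(\log N_i)^{1/2}d^{-1/14}\big).
\end{equation}
If $d=q_i^3$, then $f_i/d=(F_iq_i)^{1/2}$ and the right side of \eqref{allblocks} is $O((F_iq_i)^{1/2})$. By Markov's inequality, $X\ll(F_iq_i)^{1/2}$ except with probability $\exp(-q_i^{1/2})$.

If $d=q_i^4$, the right side of \eqref{allblocks} is
\[ \ll q_i^{1/7}(\log N_i)^{1/2}\big(q_i^{-1/2}+q_i^{-2/7}\big)\ll1. \]
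Hence $\Pr(X\geq77L)\ll u^{-77}=q_i^{-11}$. In either case, summing over the $d$ classes gives a failure probability $O(q_i^{-7})=O(N_i^{-1})$.
\end{proof}

We say that $\A_i$ is \emph{well spread} if it satisfies (i) and (ii) of Lemma \ref{spread}.

\section{Concentration (Step \ref{stepIII})}\label{sec:conc}

\subsection{Lemmas}
The representations that join a block to the earlier ones are counted by
\begin{align*}
 Y_i(n)&:=|\{(b,a)\in\B_i\times\A_i: b+a=n\}|,\\
 Z_i(n)&:=|\{(b,a,a')\in\B_i\times\A_i\times\A_i: b+a+a'=n\}|.
\end{align*}
Both vanish for $n\geq9N_{i+1}$. Let $\Psi(n)$ be the upper bound in part (a) of the Main Theorem. Note that $\Psi(n)\ll F(n)+\log n$, and that $\Psi(n)\asymp\Psi(n')$ when $n\asymp n'$.

\begin{lem}\label{pairs}
Let $i$ be large. Condition on any outcome of $\B_1,\ldots,\B_{i-1}$ for which $\A_i$ is well spread. Then:
\begin{enumerate}[(i)]
 \item with probability $1-O(N_i^{-2})$, we have $Y_i(n)\ll\Psi(N_i)$ for all $n$;
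 \item $\E\exp\big(Y_i(n)/(KF_i)\big)\ll1$ for each $n$.
\end{enumerate}
\end{lem}
\begin{proof}
We claim that
\begin{equation}\label{poisson}
 \log\E\,u^{Y_i(n)/K}\ll(u-1)F_i\qquad(1\leq u\leq q_i^{1/2}).
\end{equation}
If $i$ is dense, $Y_i(n)$ is binomial with mean at most $p_i|\A_i|\leq8KF_i$, and \eqref{mgf} applies. If $i$ is sparse, use Lemma \ref{fund} with $w$ the indicator of $(n-\A_i)\cap I_i$, $V=K$ and $W=K(F_iq_i)^{1/2}$. Its condition on $u$ holds because $17F_i^{1/2}q_i\leq\sqrt{m_i}$ for large $i$. This proves \eqref{poisson}.

Taking $u=e^{1/F_i}$ gives (ii). Now take $u=2+(\log N_i)/F_i$, so that $(u-1)F_i=F_i+\log N_i$. By Markov's inequality, except with probability $N_i^{-3}$,
\[ Y_i(n)\ll\frac{F_i+\log N_i}{\log u}\ll\Psi(N_i). \]
Summing over $n<9N_{i+1}$ gives (i).
\end{proof}

The next lemma is needed only for part (c).

\begin{lem}\label{triples}
With probability $1-O(N_i^{-1/2})$, we have $Z_i(n)\ll f_iF_i$ for all $n$.
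\end{lem}
\begin{proof}
Let $i$ be large, and let $k$ be least with $N_k>N_i^{9/10}$. Discarding an event of probability $O(N_i^{-9/10})$, we condition on an outcome of $\B_1,\ldots,\B_{i-1}$ such that $\A_k$ and $\A_i$ are well spread and the bounds of Lemmas \ref{block} and \ref{pairs}(i) hold at every index $j$ with $k\leq j<i$.

By \eqref{reg}, $|\A_k|\ll N_i^{-\theta/10}f_i$. By Lemma \ref{pairs}(i), with probability $1-O(N_i^{-2})$ the number of triples with $a$ or $a'$ in $\A_k$ is, for every $n$, at most
\[ 2|\A_k|\max Y_i\ll N_i^{-\theta/10}f_i\,(F_i+\log N_i)\ll f_iF_i. \]

The other triples number at most $w(\B_i)$, where $w(x):=r_{\A',2}(n-x)$ on $I_i$ and $\A':=\bigcup_{k\leq j<i}\B_j$. Since $F_j\leq f_i^2/N_j$,
\[ \max w\leq\sum_{k\leq j<i}\big(\max r_{\B_j,2}+2\max Y_j\big)\ll\sum_{k\leq j<i}(F_j+\log N_j)\ll F_iN_i^{1/10}. \]

If $i$ is dense, $w(\B_i)$ is a sum of independent variables and has mean at most $p_i|\A_i|^2\ll f_iF_i$. By \eqref{tail}, except with probability $N_i^{-3}$,
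\[ w(\B_i)\ll f_iF_i+F_iN_i^{1/10}\log N_i\ll f_iF_i. \]

If $i$ is sparse, a class modulo $q_i^3$ has weight at most
\[ W:=Kf_i\cdot K(F_iq_i)^{1/2}=K^2F_iq_i^4. \]
A class $R$ modulo $q_i^4$ contains $O(\sqrt{m_i}\,F_i)$ elements of $\B_i$. Hence $w(R\cap\B_i)\ll F_i^{3/2}q_i^{3/2+7/10}$, and we may take $V:=q_i^3$. Lemma \ref{fund} applies with $u=2$ and gives
\[ \log\E\,2^{w(\B_i)/V}\ll F_i^{3/2}q_i^{1/2}=f_iF_i/V. \]
So $w(\B_i)\ll f_iF_i$ except with probability $\exp(-q_i^{1/2})$. In both cases we finish by summing over $n<9N_{i+1}$.
\end{proof}

\subsection{Proof of the Main Theorem}
We first select an outcome. Let $i$ be large and suppose that $\A_i$ is well spread. By Lemma \ref{pairs}(ii) and Markov's inequality, there is a constant $C$ such that
\begin{equation}\label{moment}
 \sum_{n<9N_{i+1}}\exp\Big(\frac{Y_i(n)}{KF_i}\Big)\leq CN_i
\end{equation}
has probability at least $1/2$, given the earlier blocks. Sample the blocks in order, conditioning $\B_i$ on \eqref{moment} whenever $i$ is large and $\A_i$ is well spread. In this modified process, an event determined by $\B_1,\ldots,\B_i$ has at most $2^i$ times its original probability. The series $\sum_i2^iN_i^{-1/2}$ converges. By the Borel--Cantelli lemma, there are an outcome and an index $i_0$ such that, for every $i\geq i_0$, the set $\A_i$ is well spread and both \eqref{moment} and the bounds of Lemmas \ref{block}, \ref{pairs}(i) and \ref{triples} hold. Fix such an outcome and put
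\[ n_0:=3N_{i_0},\qquad\A^*:=\bigcup_{i\geq1}\B_i,\qquad\A:=\{0,1,\ldots,n_0\}\cup\A^*. \]

\smallskip\noindent\emph{Lower bounds.}
Lemma \ref{block} gives $r_{\A,2}(n)\gg F(n)$ for all $n\geq n_0$, and each smaller $n$ equals $0+n$. So $\A$ is a $2$-basis. Moreover
\[ A(x)\ll1+\sum_{N_i\leq x}f_i\ll f(x),\qquad A(x)^2\geq\sum_{n\leq x}r_{\A,2}(n)\gg f(x)^2. \]
The lower bounds in (c) follow by induction from
\begin{equation}\label{lift}
 r_{\A,h+1}(n)\geq A(n/2)\min_{n/2\leq n'\leq n}r_{\A,h}(n').
\end{equation}

\smallskip\noindent\emph{Upper bounds.}
Given a representation of $n$ by $h$ elements of $\A^*$, let $i$ be least such that all the summands lie in $\A_{i+1}$. One summand lies in $\B_i$, so $N_i\leq n<3hN_{i+1}$. For fixed $h$, this leaves a set $J_h(n)$ of $O(1)$ indices, all with $N_i\asymp n$.

For $h=2$ and large $n$ we obtain
\[ r_{\A,2}(n)\leq2(n_0+1)+\sum_{i\in J_2(n)}\big(r_{\B_i,2}(n)+2Y_i(n)\big)\ll F(n)+\max_{i\in J_2(n)}Y_i(n). \]
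Lemma \ref{pairs}(i) now gives (a). For small enough $c>0$, the same inequality gives
\[ \exp\Big(c\,\frac{r_{\A,2}(n)}{F(n)}\Big)\ll\sum_{i\in J_2(n)}\exp\Big(\frac{Y_i(n)}{KF_i}\Big). \]
By \eqref{moment}, the sum of this over $n\leq x$ is $O(\sum_{N_i\leq x}N_i)=O(x)$. This proves (b).

Finally let $h\geq3$ and $i\in J_h(n)$. Choose the position of a summand in $\B_i$, and the values of $h-3$ other summands, in $O(f_i^{h-3})$ ways. The three remaining summands have a prescribed sum, so they can be chosen in at most
\[ \max Z_i+2|\A_{i+1}|\max r_{\B_i,2}\ll f_iF_i \]
ways. Hence $r_{\A^*,h}(n)\ll f(n)^h/n$. The representations with a summand in $[0,n_0]$ number $O(\max_{n-n_0\leq n'\leq n}r_{\A,h-1}(n'))$. This is $O(f(n)^h/n)$, by (a) when $h=3$ and by induction when $h>3$. This proves (c).\qed

\section{The exact range for higher orders}\label{sec:range}
Throughout this section $h$ and $f$ are as in Theorem \ref{range}. Put
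\[ G_t(x):=\sup_{1\leq y\leq x}\frac{f(y)^t}{y},\qquad H_t(n):=\frac{f(n)^t}{n}+G_{t-1}(n)+\log n. \]
Both increase with $t$. Condition (iii) of the theorem says that $G_{h-1}(x)\ll f(x)^h/x$.

\subsection{An upper bound for random sets}
Let $\omega$ contain each $x\in\N$ independently with probability $p(x)$, where $p(x)\ll f(x)/x$ for $x\geq1$. For a tuple $\bb=(b_1,\ldots,b_t)$ of positive integers, let $\rho_{\bb}(n)$ count the solutions of $b_1x_1+\cdots+b_tx_t=n$ in distinct elements of $\omega$. As in Vu \cite{vu} and T\'afula \cite{taf26}, we treat the solutions with a small entry separately. Implied constants in this subsection may depend on $\bb$ and $p$.

\begin{prop}\label{upper}
For each $\bb$ of length $t$, almost surely $\rho_{\bb}(n)\ll H_t(n)$ for all large $n$.
\end{prop}
\begin{proof}
We use induction on $t$, the case $t=1$ being trivial. Let $t\geq2$ and $\delta:=1/(4h)$. By \eqref{sum}, $\sum_{x\leq z}p(x)\ll f(z)$. Every solution has an entry $x_j\asymp n$, which is determined by the other entries and has $p(x_j)\ll f(n)/n$. Therefore $\E\rho_{\bb}(n)\ll f(n)^t/n$.

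\smallskip\noindent\emph{Solutions with an entry at most $n^{1-\delta}$.}
By the same argument and \eqref{reg}, their expected number is
\[ \ll f(n^{1-\delta})f(n)^{t-1}/n\ll n^{-\delta\theta}H_t(n). \]
The number of solutions containing a given integer is at most a sum of $t$ terms $\rho_{\bb'}(n')$, where $\bb'$ has length $t-1$ and $n'\leq n$. We have $H_{t-1}(n')\leq2H_t(n)$ for $1\leq n'\leq n$. Also, the finitely many $n'$ at which the inductive bound fails have $\rho_{\bb'}(n')\leq\log n$ once $n$ is large. So there is a constant $C$ such that, almost surely, $\Delta\leq D:=CH_t(n)$ for all large $n$.

Apply the disjointness lemma with $y=C'D$. The probability bound is $O(n^{-\delta\theta C'/(2t)})$, which is summable if $C'$ is large. So almost surely there are $O(H_t(n))$ such solutions for all large $n$.

\smallskip\noindent\emph{Solutions with all entries in $(n^{1-\delta},n]$.}
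Put $\Lambda:=1+n^{-2\delta}f(n)^t/n$. Let $\bb'$ be a subtuple of $\bb$ of length $s$, where $1\leq s\leq t-1$, and let $n'\leq n$. Count the solutions of the equation with coefficients $\bb'$ and right side $n'$ in distinct elements of $\omega\cap(n^{1-\delta},n]$. Since $f(n)\gg n^{4\delta}$, the expected number is
\[ \ll f(n)^{s-1}\cdot\frac{f(n)}{n^{1-\delta}}\leq n^{\delta}\,\frac{f(n)^{t-1}}{n}\ll n^{-\delta}\Lambda. \]
We claim that, almost surely for large $n$, all these counts are $O(\Lambda)$. For $s=1$ they are at most $1$. Given the claim for $s-1$, apply the disjointness lemma with $D$ a constant multiple of $\Lambda$ and $y$ a sufficiently large multiple of $D$. The probability bound is $O(n^{-3})$, which can be summed over $n'\leq n$ and over $n$. This gives the claim for $s$.

For the original equation, the case $s=t-1$ lets us take $D=C\Lambda$ for some constant $C$. Put $y:=C'(f(n)^t/n+\log n)$. Then $y/D\gg C'\log n$, and $2\mu/y\leq1/e$ if $C'$ is large. For large $C'$ the disjointness lemma therefore gives the bound $n^{-2}$, and the Borel--Cantelli lemma completes the induction.
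\end{proof}

Grouping equal summands writes $r_{\omega,j}(n)$ as a sum of boundedly many $\rho_{\bb}(n)$ with $\bb$ of length at most $j$. Hence, almost surely,
\begin{equation}\label{rupper}
 r_{\omega,j}(n)\ll H_j(n)\qquad\text{for each }j\geq1\text{ and all large }n.
\end{equation}

\subsection{Proof of Theorem \ref{range}}
Clearly (i) implies (ii).

\smallskip\noindent\emph{(ii) implies (iii).}
We have
\[ \sum_{n\leq x}r_{\A,h}(n)\leq A(x)^h\leq\sum_{n\leq hx}r_{\A,h}(n), \]
so \eqref{sum} gives $A(x)\asymp f(x)$. Let $x\geq y$ with $y$ large. By the pigeonhole principle, some $m\leq(h-1)y$ has $r_{\A,h-1}(m)\gg f(y)^{h-1}/y$. Since $\lceil x\rceil$ is a sum of $h$ elements of $\A$, there is $a\in\A$ with $x/h\leq a\leq x+1$. Then $a+m\asymp x$, and
\[ f(y)^{h-1}/y\ll r_{\A,h-1}(m)\leq r_{\A,h}(a+m)\ll f(x)^h/x. \]

\smallskip\noindent\emph{(iii) implies (i).}
Take $p(0):=1$ and $p(x):=\min\{1,Mf(x)/x\}$ for $x\geq1$, where $M\geq1$ is a constant to be chosen. Let $Y$ count the $h$-element subsets of $\omega\cap[n/(2h),n]$ with sum $n$. There are $\asymp n^{h-1}$ candidates, and $p(x)\asymp P:=p(n)$ on this interval. So $\mu:=\E Y\asymp n^{h-1}P^h$. Here and in the next two displays, the constants do not depend on $M$.

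For $1\leq k\leq h-1$, a given candidate shares exactly $k$ elements with $O(n^{h-k-1})$ others. As $nP\geq1$,
\[ \overline{\Delta}\ll\mu\Big(1+\sum_{k=1}^{h-1}n^{h-k-1}P^{h-k}\Big)\ll\mu\Big(1+\frac{\mu}{nP}\Big). \]
It follows that
\[ \mu^2/\overline{\Delta}\gg\min\{\mu,nP\}\gg\min\{M^h\log n,\ n^{1/h}\}. \]
For large $M$, Janson's inequality and the Borel--Cantelli lemma show that almost surely $r_{\omega,h}(n)\geq\mu/2\gg f(n)^h/n$ for all large $n$.

For $j\geq h$, condition (iii) gives $G_{j-1}(n)\leq f(n)^{j-h}G_{h-1}(n)\ll f(n)^j/n$, and so $H_j(n)\ll f(n)^j/n$. For each fixed $k$, the random set $\omega\cup\{0,\ldots,k\}$ also satisfies the hypotheses of Proposition \ref{upper}. So \eqref{rupper} holds almost surely for all these sets at once, with constants depending on $k$.

Fix an outcome with all these properties, and take $k$ so large that $\A:=\omega\cup\{0,\ldots,k\}$ is an $h$-basis. Then $r_{\A,h}(n)\asymp f(n)^h/n$, which gives $A(x)\asymp f(x)$ as above. The upper bounds in \eqref{goal} come from \eqref{rupper}, and the lower bounds follow by induction from \eqref{lift}.

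\smallskip\noindent\emph{A function for which (iii) fails.}
Let $h\geq3$ and $\beta:=1/(h(h-1))$. For large $x$ put
\[ f(x):=(x\log x)^{1/h}\,x^{\beta(1+\sin\log\log x)}. \]
Then
\[ \frac{xf'(x)}{f(x)}=\frac1h+\beta(1+\sin\log\log x+\cos\log\log x)+o(1)\asymp1, \]
so $f$ is admissible. Also $(x\log x)^{1/h}\leq f(x)\leq x^{2/3+o(1)}$. Let $x\to\infty$ through values with $\sin\log\log x=-1$, and put $y:=x^{\exp(-\pi)}$. Then $f(x)^h/x=\log x$. On the other hand $\sin\log\log y=1$, so $f(y)^{h-1}/y\geq y^{1/h}$, which is a fixed positive power of $x$.\qed

\section{Further remarks}\label{sec:rem}

\begin{rem}
We have neither proved nor disproved the Erd\H{o}s--Tur\'an conjecture. For $f(x)=x^{1/2}$, the representations within a single block are bounded in number, so the factor $\log n/\log\log n$ comes entirely from the terms $Y_i(n)$. We do not know whether this order is optimal among all $2$-bases. Nor do we know whether the two-sided estimate $r_{\A,2}(n)\asymp F(n)$ is possible when $1\ll F(x)=o(\log x)$. Parts (a) and (b) give it outside a set of arbitrarily small upper density, with a constant depending on that density.
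\end{rem}

\begin{rem}
For $h\geq3$ we have not gone below the Erd\H{o}s--Tetali bound $O(\log n)$. Step \ref{stepI} would require a basis of order $h$ of $\Z/m\Z$ whose $h$-fold representation function is bounded independently of $m$, and we know of no such analogue of the Ruzsa--Chen theorem.
\end{rem}

\begin{thebibliography}{99}

\bibitem{chen}
Y.-G. Chen, \emph{The analogue of Erd\H{o}s--Tur\'an conjecture in $\Z_m$}, J. Number Theory \textbf{128} (2008), 2573--2581.

\bibitem{dsz}
Y. Ding, Y.-C. Sun, and L. Zhao, \emph{An improved upper bound on the Ruzsa number}, arXiv:2607.06167.

\bibitem{dubickas}
A. Dubickas, \emph{A basis of finite and infinite sets with small representation function}, Electron. J. Combin. \textbf{19} (2012), no.~1, Paper 6.

\bibitem{erdos}
P. Erd\H{o}s, \emph{Problems and results in additive number theory}, Colloque sur la Th\'eorie des Nombres (Bruxelles), 1956, pp.~127--137.

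\bibitem{erdtet}
P. Erd\H{o}s and P. Tetali, \emph{Representations of integers as the sum of $k$ terms}, Random Structures Algorithms \textbf{1} (1990), 245--261.

\bibitem{erdtur}
P. Erd\H{o}s and P. Tur\'an, \emph{On a problem of Sidon in additive number theory, and on some related problems}, J. London Math. Soc. \textbf{16} (1941), 212--215.

\bibitem{jpsz}
V. Jain, H. T. Pham, M. Sawhney, and D. Zakharov, \emph{An explicit economical additive basis}, arXiv:2405.08650.

\bibitem{jlr}
S. Janson, T. {\L}uczak, and A. Ruci\'nski, \emph{Random graphs}, Wiley, New York, 2000.

\bibitem{janruc}
S. Janson and A. Ruci\'nski, \emph{The infamous upper tail}, Random Structures Algorithms \textbf{20} (2002), 317--342.

\bibitem{kol}
M. N. Kolountzakis, \emph{An effective additive basis for the integers}, Discrete Math. \textbf{145} (1995), 307--313.

\bibitem{labpra}
I. {\L}aba and M. Pramanik, \emph{Arithmetic progressions in sets of fractional dimension}, Geom. Funct. Anal. \textbf{19} (2009), 429--456.

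\bibitem{ruzsa}
I. Z. Ruzsa, \emph{A just basis}, Monatsh. Math. \textbf{109} (1990), 145--151.

\bibitem{shmsuo}
P. Shmerkin and V. Suomala, \emph{Spatially independent martingales, intersections, and applications}, Mem. Amer. Math. Soc. \textbf{251} (2018), no.~1195.

\bibitem{taf19}
C. T\'afula, \emph{An extension of the Erd\H{o}s--Tetali theorem}, corrected version, arXiv:1807.10200.

\bibitem{taf26}
C. T\'afula, \emph{Representation functions with prescribed rates of growth}, Random Structures Algorithms \textbf{69} (2026), no.~1, e70088; arXiv:2405.01530.

\bibitem{taflin}
C. T\'afula, \emph{Bounded asymptotic bases for linear forms}, arXiv:2609.11848.

\bibitem{vu}
V. H. Vu, \emph{On a refinement of Waring's problem}, Duke Math. J. \textbf{105} (2000), 107--134.

\end{thebibliography}
\end{document}
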